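\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\numberwithin{equation}{subsection}

\begin{document}

\begin{center}
{\Large\textbf{Stability thresholds of Fano manifolds\\ that no divisor computes}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

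{\small\noindent\textbf{Abstract.} We determine the stability thresholds of certain smooth Fano varieties fibred in cubic surfaces. In every dimension $n\geq 120$, this yields a Fano manifold whose stability threshold is computed by no prime divisor. The minimizing valuation is unique up to scaling, and its graded ring is not finitely generated. For large $n$, the threshold can be made smaller than $\frac{n+2}{n}$.}

\section{Introduction.}

We work over the complex numbers.

\subsection{Introduction.}

Let $L$ be an ample divisor on a smooth projective variety $X$. A basis $g_1,\ldots,g_{N_k}$ of $H^0(X,kL)$ determines the $\Q$-divisor
\[
D=\frac{1}{kN_k}\sum_{i=1}^{N_k}\dv(g_i),
\]
which is said to be of $k$-basis type. Denote by $\delta_k(X,L)$ the smallest log canonical threshold of such a divisor. These numbers were introduced by Fujita and Odaka in \cite{FO}.

The same divisors can be measured by one valuation at a time. Let $v$ be a nontrivial real valuation of $\C(X)$ whose log discrepancy $A_X(v)$ is finite. Let $S_k(v)$ be the largest value of $v$ on a divisor of $k$-basis type. Blum and Jonsson proved in \cite{BJ} that $S_k(v)$ converges to a number $S(v)$, and that
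\[
\lim_{k\to\infty}\delta_k(X,L)=\inf_{G}\frac{A_X(\ord_G)}{S(\ord_G)}=\min_v\frac{A_X(v)}{S(v)},
\]
where $G$ runs through the prime divisors over $X$.

\begin{definition}
This number is the stability threshold $\delta(X,L)$. A valuation, or a prime divisor over $X$, \emph{computes} it if it attains the minimum. For a Fano manifold $X$, we put $\delta(X)=\delta(X,-K_X)$ and $R(X)=\bigoplus_{k\geq 0}H^0(X,-kK_X)$.
\end{definition}

The definition extends to log Fano pairs. A Fano manifold is K-stable exactly when $\delta(X)>1$ (see \cite{LXZ}), and in this case it carries a K\"ahler--Einstein metric (see \cite{CDS} and \cite{Ti}).

The minimum is always attained by a quasi-monomial valuation (see \cite{KL}). Whether it is attained by a divisor is more delicate. For Fano manifolds that are not K-stable, this was studied by Blum, Liu and Zhou in \cite{BLZ}. Liu, Xu and Zhuang then settled the Optimal Destabilization Conjecture and the Higher Rank Finite Generation Conjecture in a range that includes some K-stable varieties.

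\begin{theorem}[{\cite[Theorems~1.1 and 1.2]{LXZ}}]
\label{theorem:LXZ}
Let $X$ be a Fano manifold of dimension $n$ with $\delta(X)<\frac{n+1}{n}$. Then $\delta(X)$ is rational and is computed by a prime divisor over $X$. Moreover, the ring $\gr_vR(X)$ is finitely generated for every valuation $v$ that computes $\delta(X)$.
\end{theorem}

Their theorem holds for all log Fano pairs. In that generality, some bound on $\delta$ is needed.

\begin{example}
\label{example:cubic}
Let $V$ be a smooth cubic surface. Abban and Zhuang showed in \cite{AZ} that $\delta(V)$ equals $\frac32$ or $\frac{27}{17}$. On the other hand, they found a log Fano pair $(V,\Delta)$ with
\[
\delta(V,\Delta)=\frac{9}{25-8\sqrt6},
\]
and a log canonical place of an anticanonical curve on $V$ whose graded ring is not finitely generated (see \cite[Theorem~1.4]{AZ}).
\end{example}

The boundary in Example~\ref{example:cubic} can be chosen to favour a prescribed valuation. A manifold offers no such freedom, and this leaves the following problem.

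\begin{question}
\label{question:main}
Is the stability threshold of every Fano manifold computed by a prime divisor, or at least by a valuation with finitely generated graded ring?
\end{question}

We answer both parts in the negative.

\begin{theorem}
\label{theorem:main}
For every $n\geq 120$, there is a Fano manifold $X$ of dimension $n$ with the following properties.
\begin{enumerate}
\item Up to scaling, exactly one valuation $u$ computes $\delta(X)$. It is quasi-monomial of rational rank $2$. In particular, no prime divisor over $X$ computes $\delta(X)$.
\item The ring $\gr_uR(X)$ is not finitely generated.
\item The number $\delta(X)$ is algebraic and irrational. Its degree over $\Q$ is at least $c_0n/\log n$, where $c_0>0$ is an absolute constant.
\end{enumerate}
For all sufficiently large $n$, one can also arrange that
\[
\frac{n+1}{n}<\delta(X)<\frac{n+2}{n}.
\]
\end{theorem}

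\begin{corollary}
If $\frac{n+1}{n}$ is replaced by $\frac{n+2}{n}$ in Theorem~\ref{theorem:LXZ}, then each of its three conclusions fails for some K\"ahler--Einstein Fano manifold in every sufficiently large dimension.
\end{corollary}

Our manifolds are families of pointed cubic surfaces over a double cover of $\mathbb{P}^{n-2}$. The tangent plane sections at the marked points sweep out a divisor $E$ with normal crossings along the marked section. The family is twisted so that $E$ accounts for almost all of a suitable basis type divisor. Thus $E$ takes over the role of the boundary in Example~\ref{example:cubic}, and only the log canonical places of $(X,E)$ can compute $\delta(X)$. On these places the function $S$ is bounded by an explicit strictly concave function. The bound is attained at its maximum, which is an irrational point.

We use compatible bases and inversion of adjunction as in \cite{AZ}. Treating the tangent hyperplane section separately, and bounding what remains by its degree, is familiar from the study of global log canonical thresholds (see \cite{Pu} and \cite{CPW}). The basis in Section~\ref{subsection:sections} is modelled on the theta functions of \cite{GHK}, although we need no result about them.

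We have not tried to optimize the number $120$, and we end this section with what our method leaves open.

\begin{question}
Is the stability threshold of every smooth Fano threefold computed by a prime divisor?
\end{question}

\section{Stability threshold of a double space}

\subsection{Log discrepancies and bases.}

Let $Y$ be a smooth variety. We will use the following standard facts (see \cite{Ko} and \cite{JM}).
\begin{itemize}
\item[F\,1.] Let $D$ be an effective divisor on $Y$, and let $t>0$. The pair $(Y,\frac1tD)$ is log canonical if and only if $v(D)\leq tA_Y(v)$ for all valuations $v$ centered on $Y$. It is enough to test divisorial valuations. The condition holds if $D$ has multiplicity at most $t$ at every point.
\item[F\,2.] Let $Z\subset Y$ be a smooth divisor, and let $\Delta$ be an effective $\Q$-divisor that contains no component of $Z$. If $(Z,\Delta|_Z)$ is log canonical at a point, then so is $(Y,Z+\Delta)$.
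\item[F\,3.] Let $Y'\to Y$ be a dominant generically finite morphism of smooth varieties with ramification divisor $D$. If $w$ is a divisorial valuation centered on $Y'$, then its restriction to $\C(Y)$ satisfies $A_Y(w)=A_{Y'}(w)+w(D)$.
\end{itemize}
We also need a fact about bases (see \cite[Lemma~3.1]{AZ} and \cite[Section~3]{BJ}).
\begin{itemize}
\item[F\,4.] Any two filtrations of a finite-dimensional vector space admit a common compatible basis. If a basis of $H^0(X,kL)$ is compatible with the filtration defined by $v$, then its basis type divisor $D$ satisfies $v(D)=S_k(v)$.
\end{itemize}

\begin{lemma}
\label{lemma:derivative}
Let $w$ be a divisorial valuation centered on $Y$, and let $\partial$ be a regular vector field on $Y$. Then $w(\partial g)\geq w(g)-A_Y(w)$ for every $g\in\C(Y)$.
\end{lemma}

\begin{proof}
We may assume that $w=\ord_G$ for a prime divisor $G$ on a smooth model $Y'\to Y$. The Jacobian of this morphism vanishes along $G$ to order $A_Y(w)-1$. By Cramer's rule, the lift of $\partial$ has a pole of order at most $A_Y(w)-1$ along $G$. A regular vector field on $Y'$ lowers $\ord_G$ by at most one.
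\end{proof}

\subsection{Double spaces.}

The next estimate is an instance of the method of \cite{AZ}. We include the short proof.

\begin{lemma}
\label{lemma:double-space}
Let $B\to\mathbb{P}^m$ be a double cover branched along a smooth hypersurface, and let $L$ be the pull-back of a hyperplane. Then $\delta(B,L)\geq\frac{m+1}{2}$.
\end{lemma}

\begin{proof}
Let $w$ be a divisorial valuation, and let $O$ be a closed point of its center. Cut $B$ successively by $m-1$ general hyperplanes through the image of $O$. This gives a flag of smooth irreducible subvarieties
\[
B\supset B_1\supset\cdots\supset B_{m-1}\ni O,
\]
where $L\cdot B_{m-1}=2$. All the restriction maps on sections of multiples of $L$ are surjective. Hence the Okounkov body of $L$ is the simplex with vertices $0,e_1,\ldots,e_{m-1},2e_m$.

Let $D$ be a divisor of $k$-basis type that is compatible with $w$ and with the flag. Let $(\nu_1,\ldots,\nu_m)$ be its vector of successive vanishing orders along the flag. Repeated use of F\,2 gives $\lct_O(B,D)\geq 1/\max\nu_i$, so that $S_k(w)\leq A_B(w)\max\nu_i$. As $k\to\infty$, the vector $(\nu_i)$ tends to the barycenter $\frac{1}{m+1}(1,\ldots,1,2)$ of the simplex.
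\end{proof}

\section{Stability threshold of a cubic surface fibration}

\subsection{The Fano manifolds.}

Fix integers $q\geq 1$ and $n\geq 18q+102$. Let $B$ be a double cover of $\mathbb{P}^{n-2}$ branched along a smooth hypersurface of degree $2(n-2-3q)$, and let $L$ be the pull-back of a hyperplane. Then
\[
-K_B\sim(3q+1)L,\qquad \delta(B,L)\geq\frac{n-1}{2}.
\]
Let $\pi\colon\mathbf{P}\to B$ be the $\mathbb{P}^3$-bundle whose tautological class $H$ satisfies
\[
\pi_*\cO_{\mathbf P}(H)=\cO_B\oplus\cO_B(qL)\oplus\cO_B(2qL)\oplus\cO_B(3qL).
\]
We write $L$ also for its pull-backs. The summands give fibre coordinates $z_i\in H^0(\mathbf{P},H-iqL)$ for $0\leq i\leq 3$. Choose general sections $b\in H^0(B,3qL)$ and $c\in H^0(B,6qL)$. In particular, the divisor $b=0$ is smooth. Let $X\subset\mathbf{P}$ be the zero locus of
\[
F=z_0^2z_3-z_0z_1z_2+z_1^3+bz_2^3+cz_3^3.
\]
Denote by $\Gamma\subset X$ the section $z_1=z_2=z_3=0$, and by $E\subset X$ the divisor $z_3=0$.

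\begin{lemma}
\label{lemma:smooth}
The cubic form $F$ is irreducible for all values of $b$ and $c$ in any field containing $\C$. The variety $X$ is a Fano manifold of dimension $n$, and $-K_X\sim(H+L)|_X$.
\end{lemma}

\begin{proof}
Give $z_i$ the weight $i$. For constant $b$ and $c$, the part of $F$ of lowest weight is $z_0^2z_3-z_1(z_0z_2-z_1^2)$. It is linear in $z_3$ with coprime coefficients, so it is irreducible. Hence so is $F$.

Consider the linear system spanned by $z_0^2z_3$, $z_0z_1z_2$, $z_1^3$ and all the sections $bz_2^3$ and $cz_3^3$. Its base locus is $\Gamma$. After rescaling the $z_i$ by constants, its general member has the form $F=0$. Thus $X\setminus\Gamma$ is smooth by Bertini's theorem. Along $\Gamma$ we have $\partial F/\partial z_3=z_0^2\neq0$. Finally, $-K_{\mathbf P}\sim 4H-6qL+(3q+1)L$ and $X\sim 3H-3qL$, and the difference $H+L$ is ample.
\end{proof}

The coordinate $z_2$ vanishes nowhere on $E\setminus\Gamma$. There we put
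\[
\xi=\frac{z_1}{z_2},\qquad \zeta=\frac{z_0}{z_2}-\xi^2.
\]
Over an affine open set $U\subset B$ on which $L$ is trivialized, we get
\begin{equation}
\label{equation:E}
E\setminus\Gamma=\big\{\xi\zeta=b\big\}\subset U\times\mathbb{A}^2.
\end{equation}
This variety is smooth, and so are its divisors $\xi=0$ and $\zeta=0$.

Near $\Gamma$ we use the coordinates $x,y$ defined by
\begin{equation}
\label{equation:xy}
z_0=1+bx^3+b^2y^3,\qquad z_1=x+by^2,\qquad z_2=y+x^2.
\end{equation}
The polynomial $z_0z_1z_2-z_1^3-bz_2^3$ vanishes for $x=0$ and for $y=0$. It has quadratic part $xy$, and it equals $xy$ when $b=0$. So the equation $F=0$ becomes
\begin{equation}
\label{equation:z3}
z_3(z_0^2+cz_3^2)=xy(1+bh),\qquad h\in(x,y)\subset\C[b,x,y].
\end{equation}
This determines $z_3$ as $xy$ times a power series with constant term $1$. Formulas (\ref{equation:xy}) and (\ref{equation:z3}) define an \'etale neighbourhood of $\Gamma|_U$ in $X$, in which the locus $x=y=0$ maps isomorphically onto $\Gamma|_U$. Valuations centered in $\Gamma|_U$ lift to it with the same log discrepancy. In this neighbourhood $E$ is given by $xy=0$. Thus $E$ has normal crossings, and $(X,E)$ is log canonical.

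For $\alpha,\beta>0$, let $u_{\alpha,\beta}$ be the monomial valuation at the generic point of $\Gamma$ with weights $\alpha$ for $x$ and $\beta$ for $y$. It is trivial on $\C(B)$, and
\[
A_X(u_{\alpha,\beta})=u_{\alpha,\beta}(E)=\alpha+\beta.
\]

\subsection{Anticanonical sections.}
\label{subsection:sections}

In this subsection, regard $b$ and $c$ as indeterminates, and put
\[
\cR=\C[b,c,z_0,z_1,z_2,z_3]/(F)=\bigoplus_{\ell\geq0}\cR_\ell,
\]
where $\ell$ is the degree in the $z_i$. This domain has a second grading, called the weight, in which $z_i,b,c$ have weights $i,-3,-6$. An element of degree $\ell$ and weight $w$ defines a section of $\ell H-wqL$ on $X$. By (\ref{equation:xy}) and (\ref{equation:z3}), every element of $\cR$ has an expansion in $\C[b,c][[x,y]]$. Expansion preserves weights if $x$ and $y$ have weights $1$ and $2$.

An \emph{index} is a pair of integers $(\ell,p)$ with $0\leq p<3\ell$, or the pair $(0,0)$. Put $\vartheta_{0,0}=1$ and, for $\ell\geq1$,
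\[
\vartheta_{\ell,p}=\begin{cases}
z_2^\ell(\xi^{2\ell}+\zeta^\ell)&\text{if }p=0,\\
z_2^\ell\,\xi^{2\ell-p}&\text{if }0<p\leq2\ell,\\
z_2^\ell\,\zeta^{p-2\ell}&\text{if }2\ell\leq p<3\ell.
\end{cases}
\]
The weight of $\vartheta_{\ell,p}$ is $w_{\ell,p}=\min\{p,6\ell-2p\}$.

\begin{lemma}
\label{lemma:theta}
The elements $\vartheta_{\ell,p}$ form a basis of $\cR/(z_3)$ over $\C[b,c]$.
\end{lemma}

\begin{proof}
The ring $\cR/(z_3)$ is a domain. Division by $z_2^\ell$ embeds its part of degree $\ell$ into $\C[c,\xi,\zeta]$, where $b=\xi\zeta$. The last ring is free over $\C[b,c]$ with basis $1,\xi^j,\zeta^j$ ($j>0$). For $\ell\geq1$, let $V_\ell$ be the submodule spanned by
\[
\xi^j\ \ (0\leq j<2\ell),\qquad \zeta^j\ \ (0<j<\ell),\qquad \xi^{2\ell}+\zeta^\ell.
\]
The module $V_1$ is the image of the part of degree one. So it is enough to show that $V_1V_\ell=V_{\ell+1}$.

The inclusion $V_1V_\ell\subset V_{\ell+1}$ follows from $\xi\zeta=b$. Conversely, $V_1V_\ell$ contains $V_\ell$ and $\xi\cdot\xi^{2\ell-1}$, so it contains $\xi^{2\ell}$ and $\zeta^\ell$. Multiplying $\xi^{2\ell}+\zeta^\ell$ by $\xi$ and by $\xi^2+\zeta$, we see that it also contains $\xi^{2\ell+1}$ and $\xi^{2\ell+2}+\zeta^{\ell+1}$.
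\end{proof}

A \emph{lift} of $\vartheta_{\ell,p}$ is a preimage $\Theta_{\ell,p}\in\cR_\ell$ of weight $w_{\ell,p}$. For any choice of lifts, the elements $z_3^{k-\ell}\Theta_{\ell,p}$ with $\ell\leq k$ form a basis of $\cR_k$ over $\C[b,c]$. They split $\pi_*\cO_X(kH)$ into line bundles. Therefore,
\begin{equation}
\label{equation:sections}
H^0(X,-kK_X)=\bigoplus_{\ell\leq k,\ p}H^0\big(B,d_{\ell,p}L\big)\cdot z_3^{k-\ell}\Theta_{\ell,p},
\end{equation}
where
\[
d_{\ell,p}=k+q\big(3(k-\ell)+w_{\ell,p}\big),\qquad k\leq d_{\ell,p}\leq(3q+1)k.
\]

On the branch $y=0$ of $E$ we have $(z_2,\xi,\zeta)=(x^2,x^{-1},bx)$. On the branch $x=0$ we have $(z_2,\xi,\zeta)=(y,by,y^{-1})$. Hence $\Theta_{\ell,0}$ has constant term $1$. Writing $t_+=\max\{t,0\}$, for $p>0$ we obtain
\begin{equation}
\label{equation:branches}
\Theta_{\ell,p}\big|_{y=0}=b^{(p-2\ell)_+}x^p,\qquad
\Theta_{\ell,p}\big|_{x=0}=b^{(2\ell-p)_+}y^{3\ell-p}.
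\end{equation}
In particular, $u_{\alpha,\beta}(\Theta_{\ell,p})$ is at most
\[
m_{\ell,p}=\min\big\{\alpha p,\ \beta(3\ell-p)\big\}.
\]
To reach this value without dividing by $b$, we need the following.

\begin{lemma}
\label{lemma:divisible}
Suppose that $0<\beta<3\alpha$. Let $g\in\cR_\ell$ be nonzero, and suppose that $\alpha i+\beta j=u_{\alpha,\beta}(g)$. Then the coefficient of $x^iy^j$ in $g$ is divisible by $b^{(j-\ell)_+}$.
\end{lemma}

\begin{proof}
Regard the expansions as elements of $\C[c]((y))[[x,b]]$. Let $\omega$ be the monomial valuation of this ring with $\omega(x)=\alpha$ and $\omega(b)=\beta$. The initial forms of $z_0,z_2,z_3$ are $1,y,xy$, and $\omega(z_1)=\min\{\alpha,\beta\}$. Since $\beta<3\alpha$, the relation
\[
z_0(z_1z_2-z_0z_3)=z_1^3+bz_2^3+cz_3^3
\]
shows that $z_1z_2-z_0z_3$ has initial form $by^3$. Hence the elements
\[
T_1=\frac{z_0}{z_2},\qquad T_2=\frac{z_3}{z_2},\qquad T_3=\frac{z_1z_2-z_0z_3}{z_2^2}
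\]
have initial forms $y^{-1}$, $x$, $by$. These are algebraically independent over $\C[c]$. Moreover,
\[
\frac{z_1}{z_2}=T_3+T_1T_2,\qquad b=T_1T_3-(T_3+T_1T_2)^3-cT_2^3.
\]
Thus $g/z_2^\ell$ is a polynomial in $c,T_1,T_2,T_3$, and the initial form of $g$ is $y^\ell$ times a polynomial in $c,y^{-1},x,by$.

Put $\lambda=u_{\alpha,\beta}(g)$, and take a monomial $b^{e'}x^{i'}y^{j'}$ of this initial form. Then $j'\leq\ell+e'$ and $\alpha i'+\beta j'\geq\lambda$. So
\[
\omega(g)=\alpha i'+\beta e'\geq\lambda-\beta\ell.
\]
If $b^ex^iy^j$ occurs in $g$ and $\alpha i+\beta j=\lambda$, then $\alpha i+\beta e\geq\lambda-\beta\ell$. This means that $e\geq j-\ell$.
\end{proof}

\begin{proposition}
\label{proposition:lifts}
Suppose that $0<\beta<2\alpha$ and that $\beta/\alpha$ is irrational. Then the lifts can be chosen so that $u_{\alpha,\beta}(\Theta_{\ell,p})=m_{\ell,p}$ for all indices.
\end{proposition}

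\begin{proof}
Put $u=u_{\alpha,\beta}$, $\theta=\frac{3\beta}{\alpha+\beta}$ and $\eta=\alpha\theta=\beta(3-\theta)$. Then
\[
\theta<2,\qquad \eta<\alpha+\beta,\qquad m_{\ell,p}\leq\eta\ell.
\]
Distinct monomials in $x,y$ have distinct values. By (\ref{equation:branches}), a lift with value $m_{\ell,p}$ has initial term $x^p$ if $p<\theta\ell$, and $b^{(2\ell-p)_+}y^{3\ell-p}$ if $p>\theta\ell$.

We argue by induction on $\ell$, the case $\ell=0$ being trivial. Let $g$ be a lift of $\vartheta_{\ell,p}$ with $u(g)<m_{\ell,p}$. Let $\phi x^iy^j$ be its initial term, where $\phi\in\C[b,c]$. By (\ref{equation:branches}), the number $e=\min\{i,j\}$ is positive. Put $\ell'=\ell-e$. Then
\[
0\leq\alpha(i-e)+\beta(j-e)<\eta\ell-e(\alpha+\beta)<\eta\ell',
\]
so that $0<\ell'<\ell$.

If $i\geq j$, put $p'=i-j$. Then $p'<\theta\ell'$ and $j<\ell$. If $i<j$, put $p'=3\ell'-(j-i)$. Then $\theta\ell'<p'<3\ell'$ and $2\ell'-p'=j-\ell$. In both cases, the induction hypothesis shows that $z_3^e\Theta_{\ell',p'}$ has initial term $b^{(j-\ell)_+}x^iy^j$. By Lemma~\ref{lemma:divisible},
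\[
g-\frac{\phi}{b^{(j-\ell)_+}}\,z_3^e\,\Theta_{\ell',p'}
\]
belongs to $\cR_\ell$. It has the same weight as $g$, so it is a lift of $\vartheta_{\ell,p}$ with larger value. Only finitely many monomials have value below $m_{\ell,p}$, so the process stops.
\end{proof}

\subsection{Monomial valuations.}

Put
\[
r=3+\frac1q,\qquad \tau(\theta)=\max\{3-\theta,\ 2\theta-3\}\quad(0\leq\theta\leq3).
\]
Then $1\leq\tau(\theta)\leq3<r\leq4$. For $s=\ell/k$ and $\theta=p/\ell$, we have $d_{\ell,p}=qk\big(r-s\tau(\theta)\big)$. Let $\mu$ be the probability measure on $[0,1]\times[0,3]$ proportional to
\[
s\big(r-s\tau(\theta)\big)^{n-2}\,ds\,d\theta.
\]
For $\alpha,\beta\geq0$, define
\[
\bar s=\int s\,d\mu,\qquad
f(\alpha,\beta)=(1-\bar s)(\alpha+\beta)+\int s\min\big\{\alpha\theta,\ \beta(3-\theta)\big\}\,d\mu.
\]
Let $N_k=h^0(X,-kK_X)$. Since $h^0(B,dL)\sim 2d^{n-2}/(n-2)!$, Riemann sums give
\begin{equation}
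\label{equation:limits}
\begin{split}
\lim_{k\to\infty}\frac{1}{kN_k}\sum_{\ell\leq k,\ p}h^0(B,d_{\ell,p}L)\,\ell&=\bar s,\\
\lim_{k\to\infty}\frac{1}{kN_k}\sum_{\ell\leq k,\ p}h^0(B,d_{\ell,p}L)\big((k-\ell)(\alpha+\beta)+m_{\ell,p}\big)&=f(\alpha,\beta).
\end{split}
\end{equation}
For fixed $\tau\in[1,3]$, the density $s(r-s\tau)^{n-2}$ on $[0,r/\tau]$ has mean $\frac{2r}{(n+1)\tau}$. Restricting it to $[0,1]$ can only lower the mean. Hence
\begin{equation}
\label{equation:mean}
0<\bar s\leq\frac{8}{n+1}.
\end{equation}

Consider the polynomial
\[
P(\tau)=\frac{r^{n+1}-(r-\tau)^{n+1}}{\tau}=(n+1)\int_0^1(r-s\tau)^n\,ds
\]
and the rational number
\[
C=\frac{P'(1)}{2}+\frac{P(3)-P(1)}{4}.
\]
We have $P''>0$ on $[1,3]$. Differentiating under the integral sign, we find a rational number $\gamma>0$ such that, for every continuous function $\phi$,
\begin{equation}
\label{equation:gamma}
\int s\,\phi(\theta)\,d\mu=\gamma\int_0^3\phi(\theta)P''\big(\tau(\theta)\big)\,d\theta.
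\end{equation}
In particular, $\bar s=\frac32\gamma\big(P'(3)-P'(1)\big)$ is rational.

\begin{lemma}
\label{lemma:maximum}
The equation $P'(\tau)=C$ has a unique solution $\tau_0\in(1,3)$. On the segment $\alpha+\beta=1$, the function $f$ attains its maximum only at the point $(\alpha_0,\beta_0)=(\frac{\tau_0}{3},1-\frac{\tau_0}{3})$. The maximum equals
\[
\sigma=1-\bar s+\gamma\big(P(3)-P(\tau_0)-(3-\tau_0)C\big),
\]
and $1-\bar s<\sigma<1$.
\end{lemma}

\begin{proof}
By (\ref{equation:gamma}), the derivative of $f(1-\beta,\beta)$ with respect to $\beta$ is
\[
\gamma\int_{3\beta}^3(3-\theta)P''\big(\tau(\theta)\big)\,d\theta-\gamma\int_0^{3\beta}\theta P''\big(\tau(\theta)\big)\,d\theta.
\]
It is strictly decreasing. If $3\beta=3-\tau$ with $1\leq\tau\leq3$, it equals
\[
3\gamma\int_1^\tau P''(t)\,dt-\frac{3\gamma}{4}\int_1^3(3-t)P''(t)\,dt=3\gamma\big(P'(\tau)-C\big).
\]
This is negative for $\tau=1$ and positive for $\tau=3$, which proves the first two assertions.

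At the critical point, the two integrals in the first display are equal. So the maximum is
\[
1-\bar s+\gamma\int_{\tau_0}^3(3-t)P''(t)\,dt,
\]
which is $\sigma$ and exceeds $1-\bar s$. Finally, $\sigma<1$ because $\min\{\alpha_0\theta,\beta_0(3-\theta)\}\leq\frac34$.
\end{proof}

\begin{lemma}
\label{lemma:arithmetic}
The algebraic numbers $\tau_0$ and $\sigma$ are irrational, and $[\Q(\sigma):\Q]\geq c_0n/\log n$ for an absolute constant $c_0>0$. For fixed $q$,
\[
\lim_{n\to\infty}n(1-\sigma)=r\left(\frac{2\sqrt6}{3}-1\right).
\]
\end{lemma}

\begin{proof}
The proof is given in the Appendix.
\end{proof}

From now on, put $u=u_{\alpha_0,\beta_0}$. By Lemma~\ref{lemma:arithmetic}, it has rational rank $2$. Note that $A_X(u)=1$.

\begin{proposition}
\label{proposition:u}
We have $S(u)\geq\sigma$, and the ring $\gr_uR(X)$ is not finitely generated.
\end{proposition}

\begin{proof}
Since $\tau_0>1$, we have $\beta_0<2\alpha_0$. Choose the lifts as in Proposition~\ref{proposition:lifts}, and take a basis of each summand in (\ref{equation:sections}). On the summand with index $(\ell,p)$, the valuation $u$ takes the value $(k-\ell)+m_{\ell,p}$. So (\ref{equation:limits}) gives $S(u)\geq f(\alpha_0,\beta_0)=\sigma$.

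The initial monomials $x^iy^j$ of different summands are different. Hence these monomials are exactly the initial monomials of the nonzero sections of $-kK_X$. The corresponding triples $(k,i,j)$ form the semigroup that grades the domain $\gr_uR(X)$. If this ring were finitely generated, the semigroup would be finitely generated, and so would its face $j=0$. For $k>0$, that face consists of the triples $(k,i,0)$ with $0\leq i<3\beta_0k$. The ratio $i/k$ has no maximum on it, which is a contradiction.
\end{proof}

\subsection{Arbitrary valuations.}

Let $v$ be a nontrivial valuation of $\C(X)$ with $A_X(v)<\infty$. If its center lies in $\Gamma$, put $(\alpha,\beta)=(v(x),v(y))$. Otherwise, put $(\alpha,\beta)=(v(E),0)$. In both cases $v(E)=\alpha+\beta$, and the number
\[
a=A_X(v)-\alpha-\beta
\]
is nonnegative.

\begin{proposition}
\label{proposition:upper}
We have $S(v)\leq f(\alpha,\beta)+\kappa a$, where
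\[
\kappa=\frac{6(3q+1)}{n-1}+9\bar s.
\]
\end{proposition}

\begin{proof}
Fix $k$. Order the indices in (\ref{equation:sections}) by decreasing $\ell$ and then, for fixed $\ell$, by nondecreasing $m_{\ell,p}$. Ties are broken arbitrarily. The \emph{index} of a nonzero section $g$ is the first index $(\ell,p)$ at which it has a nonzero coefficient. Denote this coefficient by $\phi_g\in H^0(B,d_{\ell,p}L)$. Then $g=z_3^{k-\ell}g'$, where $g'$ has degree $\ell$ in the $z_i$ and
\begin{equation}
\label{equation:leading}
g'|_E=\phi_g\,\vartheta_{\ell,p}+\big(\text{terms with later indices }(\ell,p')\big).
\end{equation}

By F\,4, there is a basis of $H^0(X,-kK_X)$ compatible with $v$ and with the filtration by indices. Below, sums and products run over the elements $g$ of this basis, and $(\ell,p)$ is the index of $g$. Put
\[
G=\prod g',\qquad \Phi=\prod\phi_g,\qquad M=\sum\ell,\qquad \Lambda=\frac{1}{\lct(B,\dv\Phi)}.
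\]
For each index, the corresponding sections $\phi_g$ form a basis of $H^0(B,d_{\ell,p}L)$. Therefore,
\[
\Lambda\leq\frac{(3q+1)kN_k}{\inf_{d\geq k}\delta_d(B,L)}.
\]
By Lemma~\ref{lemma:double-space} and (\ref{equation:limits}), we get $\limsup_k\frac{3\Lambda+9M}{kN_k}\leq\kappa$. Also,
\[
kN_kS_k(v)=\sum(k-\ell)(\alpha+\beta)+v(G).
\]
In view of (\ref{equation:limits}), it is enough to prove that
\begin{equation}
\label{equation:claim}
v(G)\leq\sum m_{\ell,p}+(3\Lambda+9M)\,a.
\end{equation}
We work over an affine open set $U\subset B$ that trivializes $L$ and meets the image of the center of $v$.

\medskip
\textbf{CASE A.} The center of $v$ is not contained in $E$.

Here $a=A_X(v)$. By F\,1, it is enough to show that $w(G)\leq(3\Lambda+9M)A_X(w)$ for every divisorial valuation $w$ centered on $X\setminus E$ over $U$.

Put $z_3=1$. Since $F$ is monic in $z_1$, the coordinates $z_0,z_2$ define a finite flat morphism of degree $3$ from this open set to $Y=U\times\mathbb{A}^2$. Its ramification divisor is given by $\partial F/\partial z_1$. Every local ring of a fibre has the form $\C[t]/(t^j)$ with $j\leq3$, and $\partial F/\partial z_1$ has nonzero image in it. So the ramification divisor has multiplicity at most $2$ everywhere. By F\,1 and F\,3,
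\[
A_Y(w)\leq3A_X(w).
\]

Write $g'$ as a polynomial in $z_0,z_1,z_2$ over $\cO(U)$, of degree at most $2$ in $z_1$. Let $\phi$ be a coefficient of smallest value. Since $\phi_g$ is an $\cO(U)$-linear combination of the coefficients, we have $w(\phi)\leq w(\phi_g)$.

Let $\mathfrak o$ be the valuation ring of the restriction of $w$ to $\C(B)$. The algebra $\mathfrak o[z_0,z_1,z_2]/(F)$ is free of rank $3$ over $\mathfrak o[z_0,z_2]$, and $w$ is nonnegative on it. By Lemma~\ref{lemma:smooth}, its reduction modulo the maximal ideal of $\mathfrak o$ is a domain. The element $g'/\phi$ has nonzero reduction. Hence its norm $\mathrm{Nm}\in\mathfrak o[z_0,z_2]$ has a unit coefficient. The norm has degree at most $3\ell$ and is divisible by $g'/\phi$.

Let $z_0^iz_2^j$ be a monomial of largest degree among those with a unit coefficient in $\mathrm{Nm}$. Then $\partial_{z_0}^i\partial_{z_2}^j\mathrm{Nm}$ reduces to a nonzero constant, so its value is $0$. By Lemma~\ref{lemma:derivative},
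\[
w(g')\leq w(\phi_g)+w(\mathrm{Nm})\leq w(\phi_g)+3\ell A_Y(w).
\]
Summing over the basis, we obtain
\[
w(G)\leq(\Lambda+3M)A_Y(w)\leq(3\Lambda+9M)A_X(w).
\]

\medskip
\textbf{CASE B.} The center of $v$ is contained in $E$ but not in $\Gamma$.

Let $w$ be a divisorial valuation centered on the smooth variety (\ref{equation:E}), and let $A_E(w)$ be its log discrepancy. Write
\[
\frac{g'}{z_2^\ell}\Big|_E=\sum_{j=-\ell}^{2\ell}h_j,
\]
where $h_j\in\cO(U)\xi^j$ for $j\geq0$ and $h_j\in\cO(U)\zeta^{-j}$ for $j<0$. By (\ref{equation:leading}), one of the $h_j$ has coefficient $\phi_g$.

The vector field $\xi\partial_\xi-\zeta\partial_\zeta$ is regular on (\ref{equation:E}) and multiplies $h_j$ by $j$. So each $h_j$ is obtained from the sum by applying a polynomial of degree at most $3\ell$ in this vector field. Moreover, $w(\xi)$ and $w(\zeta)$ are at most $A_E(w)$, since $\xi$ and $\zeta$ define smooth divisors. Lemma~\ref{lemma:derivative} now gives
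\[
w(g'|_E)\leq w(\phi_g)+5\ell A_E(w).
\]

Forgetting $\zeta$ defines a birational morphism to $U\times\mathbb{A}^1$ with Jacobian $\xi$. By F\,3,
\[
w(\Phi)\leq\Lambda\big(A_E(w)+w(\xi)\big)\leq2\Lambda A_E(w).
\]
Thus $w(G|_E)\leq(2\Lambda+5M)A_E(w)$. By F\,2, the pair
\[
\Big(X,\ E+\frac{1}{2\Lambda+5M}\dv G\Big)
\]
is log canonical along $E\setminus\Gamma$. Hence $v(G)\leq(2\Lambda+5M)a$.

\medskip
\textbf{CASE C.} The center of $v$ is contained in $\Gamma$.

Here $\alpha,\beta>0$. Divide the basis into two parts. The first consists of the elements with $\alpha p\leq\beta(3\ell-p)$, and the second consists of the others. Write $G=G_1G_2$, $\Phi=\Phi_1\Phi_2$ and $M=M_1+M_2$ accordingly.

Let $g$ belong to the first part. If $p'<p$, then $m_{\ell,p'}\leq\alpha p'<m_{\ell,p}$, so $(\ell,p')$ does not occur in (\ref{equation:leading}). It follows from (\ref{equation:branches}) that
\[
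G_1\big|_{y=0}=x^{p_1}\big(\Phi_1b^{e_1}+\text{a multiple of }x\big),
\]
where $p_1$ is the sum of the numbers $p$ over the first part. We have $p_1\leq3M_1$ and $e_1\leq M_1$.

Put $t=\Lambda+3M_1$. Since the divisor $b=0$ is smooth, the pair $\big(U,\frac1t\dv(\Phi_1b^{e_1})\big)$ is log canonical by F\,1. Apply F\,2 first to $\{x=y=0\}\subset\{y=0\}$, and then to the divisor $\{y=0\}$. We find that the effective boundary
\[
\{y=0\}+\Big(1-\frac{p_1}{t}\Big)\{x=0\}+\frac1t\dv G_1
\]
is log canonical along $\Gamma$. Evaluating $v$ on it gives
\[
v(G_1)\leq\alpha p_1+(\Lambda+3M_1)\,a.
\]

Now let $g$ belong to the second part. Then the indices $(\ell,p')$ with $p'>p$ or $p'=0$ do not occur in (\ref{equation:leading}). Hence
\[
G_2\big|_{x=0}=y^{p_2}\big(\Phi_2b^{e_2}+\text{a multiple of }y\big),
\]
where $p_2$ is the sum of the numbers $3\ell-p$ over the second part. We have $p_2\leq3M_2$ and $e_2\leq2M_2$. The same argument, with $x$ and $y$ exchanged, gives
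\[
v(G_2)\leq\beta p_2+(\Lambda+3M_2)\,a.
\]
Since $\alpha p_1+\beta p_2=\sum m_{\ell,p}$, we conclude that
\[
v(G)\leq\sum m_{\ell,p}+(2\Lambda+3M)\,a.
\]

So (\ref{equation:claim}) holds in all three cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
By (\ref{equation:mean}) and the assumption $n\geq18q+102$,
\[
\kappa+\bar s\leq\frac{18q+86}{n-1}<1.
\]
Hence $\kappa<1-\bar s<\sigma$. Proposition~\ref{proposition:upper} and Lemma~\ref{lemma:maximum} give
\[
S(v)\leq f(\alpha,\beta)+\kappa a\leq\sigma(\alpha+\beta)+\sigma a=\sigma A_X(v)
\]
for every $v$. By Proposition~\ref{proposition:u}, equality holds for $v=u$. Therefore,
\[
\delta(X)=\frac1\sigma.
\]

If $v$ computes $\delta(X)$, then $a=0$ and $(\alpha,\beta)$ is a positive multiple of $(\alpha_0,\beta_0)$. In particular, $v$ is centered in $\Gamma$ and is a log canonical place of the divisor $xy=0$. Such a valuation is monomial in $x,y$ (see \cite[Corollary~5.4]{JM}). So $v$ is a multiple of $u$, which proves the first property. The second is part of Proposition~\ref{proposition:u}, and the third follows from Lemma~\ref{lemma:arithmetic}. The choice $q=1$ covers all $n\geq120$.

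For $q=7$, Lemma~\ref{lemma:arithmetic} gives
\[
\lim_{n\to\infty}n\big(\delta(X)-1\big)=\frac{22}{7}\left(\frac{2\sqrt6}{3}-1\right)=1.989\ldots,
\]
which proves the last assertion.
\end{proof}

\setcounter{equation}{0}
\renewcommand{\theequation}{\Roman{equation}}

\section*{Appendix}

Here we prove Lemma~\ref{lemma:arithmetic}. The number $\tau_0$ is exponentially close to $\sqrt{3/2}$ without being equal to it, so Liouville's argument forces its degree to be large.

Put
\[
\psi(\tau)=\Big(1-\frac\tau r\Big)^n\Big(1+\frac{n\tau}{r}\Big),\qquad
\eta_n=\Big(\frac34\Big)^n\Big(1+\frac n4\Big).
\]
The function $\psi$ is positive and decreasing on $(0,r)$. Since $r\leq4$ and $n\geq120$, we have $\psi(1)\leq\eta_n<10^{-13}$. Differentiation gives
\[
P'(\tau)=-r^{n+1}\,\frac{1-\psi(\tau)}{\tau^2},\qquad C=-r^{n+1}\Big(\frac23-\epsilon\Big),
\]
where
\[
\epsilon=\frac{\psi(1)}{2}+\frac14\Big(1-\frac1r\Big)^{n+1}-\frac1{12}\Big(1-\frac3r\Big)^{n+1}.
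\]
Note that $\frac12\psi(1)<\epsilon<\psi(1)$. The number $\tau_0$ and all its conjugates satisfy
\begin{equation}
\label{equation:tau}
2\tau^2-3=3\big(\epsilon\tau^2-\psi(\tau)\big).
\end{equation}

\begin{lemma}
\label{appendix:size}
We have $0<2\tau_0^2-3<6\eta_n$. Every conjugate of $\tau_0$ has absolute value at most $10$.
\end{lemma}

\begin{proof}
Since $1<\tau_0<3$, equation (\ref{equation:tau}) gives $|2\tau_0^2-3|\leq27\eta_n$. So $1.2<\tau_0<1.3$, and (\ref{equation:tau}) now gives the upper bound. The lower bound follows from
\[
\psi(\tau_0)<\psi(1.2)\leq1.2\Big(\frac{14}{15}\Big)^n\psi(1)<\epsilon.
\]
If $|\tau|>10$, then $|1-\tau/r|\geq\max\{\frac32,\frac{|\tau|}{7}\}$ and $|1+n\tau/r|\geq1$. Hence
\[
|\psi(\tau)|\geq\Big(\frac32\Big)^{n-2}\frac{|\tau|^2}{49}>1+|\tau|^2,
\]
which is incompatible with (\ref{equation:tau}).
\end{proof}

\begin{lemma}
\label{appendix:degree}
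The degree $\nu=[\Q(\tau_0):\Q]$ satisfies $(203n^2q^2)^\nu\eta_n\geq1$. In particular, $\nu\geq3$.
\end{lemma}

\begin{proof}
Put $J=3q+1$ and
\[
W(t)=\frac{J^{n+1}-t^{n+1}}{J-t}.
\]
This is a monic polynomial of degree $n$ with integer coefficients, and $P(\tau)=q^{-n}W(J-q\tau)$. The equation $P'(\tau_0)=C$ reads
\[
W'(J-q\tau_0)=\frac{W'(2q+1)}{2}+\frac{W(2q+1)-W(1)}{4q}.
\]
The right-hand side is an integer, since $W(2q+1)-W(1)\equiv2qW'(2q+1)$ modulo $4q^2$. The leading coefficient of $W'$ is $n$. So $nq\tau_0$ is an algebraic integer.

By Lemma~\ref{appendix:size}, the number $n^2q^2(2\tau_0^2-3)$ is a positive algebraic integer smaller than $6n^2q^2\eta_n$. Its conjugates have absolute value at most $203n^2q^2$. Its norm from $\Q(\tau_0)$ to $\Q$ is a nonzero integer, and the inequality follows.

It remains to see that $(203n^2q^2)^2\eta_n<1$ for $n\geq18q+102$. This expression decreases with $n$ in that range. For $(q,n)=(1,120)$ it is less than $0.3$. Passing from $(q,n)$ to $(q+1,n+18)$ multiplies it by at most $2^4\cdot(1.15)^5\cdot(3/4)^{18}<1$.
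\end{proof}

\begin{lemma}
\label{appendix:quadratic}
The number $\tau_0$ has degree at most $2$ over $\Q(\sigma)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:maximum}, the number $\rho=P(\tau_0)-C\tau_0$ belongs to $\Q(\sigma)$. The polynomial $P(\tau)-C\tau-\rho$ has a multiple root at $\tau_0$. Multiply it by $\tau$, and put $Q(\tau)=r^{n+1}-C\tau^2-\rho\tau$. We get
\[
Q(\tau_0)=(r-\tau_0)^{n+1},\qquad Q'(\tau_0)=-(n+1)(r-\tau_0)^n.
\]
So $\tau_0$ is a root of $(n+1)Q(\tau)+(r-\tau)Q'(\tau)$. This is a quadratic polynomial over $\Q(\sigma)$ with leading coefficient $-(n-1)C\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:arithmetic}]
By Lemmas~\ref{appendix:degree} and \ref{appendix:quadratic}, we have $[\Q(\sigma):\Q]\geq\nu/2>1$. Since $q\leq n$, we also have
\[
\frac\nu2\geq\frac{\log(1/\eta_n)}{2\log(203n^4)}\geq\frac{c_0n}{\log n}
\]
for an absolute constant $c_0>0$.

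Now fix $q$ and let $n\to\infty$. By the definition of $\mu$ and (\ref{equation:gamma}),
\[
\frac1\gamma=\frac32(n+1)n(n-1)\int_1^3\!\!\int_0^1s(r-s\tau)^{n-2}\,ds\,d\tau
\sim\frac32\,nr^n\int_1^3\frac{d\tau}{\tau^2}=nr^n.
\]
Lemma~\ref{lemma:maximum} gives
\[
\frac{1-\sigma}{\gamma}=\frac32\big(P'(3)-P'(1)\big)-P(3)+P(\tau_0)+(3-\tau_0)C.
\]
On $[1,3]$, the functions $r^{-n-1}P$ and $r^{-n-1}P'$ converge uniformly to $\tau^{-1}$ and $-\tau^{-2}$. Moreover, $r^{-n-1}C\to-\frac23$ and $\tau_0\to\sqrt{3/2}$. So the right-hand side is asymptotic to $r^{n+1}\big(\frac{2\sqrt6}{3}-1\big)$, and the limit follows.
\end{proof}

\end{document}
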